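\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\va}{\mathbf{a}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Progressions with shifted prime difference]{On Erd\H{o}s's conjecture for progressions with shifted prime difference}
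\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subset of $\{1,\dots,N\}$ with no $k$-term arithmetic progression whose common difference is a prime minus one has density $\ll_k\exp(-(\log\log N)^{1+c_k})$ for some $c_k>0$. Hence every set of positive integers with divergent reciprocal sum contains such progressions of every length.

This is deduced from a structure theorem: at the same densities, the common differences of the $k$-term progressions in a set contain a long homogeneous progression. The main step is a lifting theorem which lets two density increments be composed at an additive cost in rank.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Green and Tao~\cite{GT}, a dense subset of the primes contains a $k$-term arithmetic progression ($k$-AP) for every $k$. Ter\"av\"ainen and Wang~\cite{TW} showed that relative density $\exp(-(\log\log\log N)^{c_k})$ in the primes up to $N$ is enough. They also pointed out what limits transference arguments: the $W$-trick removes only the primes below $\log N$, so it makes the primes pseudorandom only to accuracy $(\log N)^{-c}$. A recent preprint of OpenAI~\cite{OA} avoids this obstacle. It proves that a subset of $[N]=\{1,\dots,N\}$ without $k$-APs has density $\ll\exp(-(\log N)^{c_k})$, which settles Erd\H{o}s's conjecture that sets with divergent reciprocal sum contain arbitrarily long progressions.

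The obstacle returns when the primes constrain the common difference. A set of positive density contains $k$-APs with difference $p-1$, $p$ prime, by work of S\'ark\"ozy, Frantzikinakis--Host--Kra~\cite{FHK} and Wooley--Ziegler~\cite{WZ}. For $k=2$, Green~\cite{Gr} obtained a power saving. For $k\geq3$, bounds were given by Tao--Ter\"av\"ainen~\cite{TT} and improved by Krause--Mousavi--Tao--Ter\"av\"ainen~\cite{KMTT}, who showed that a set $A\subseteq[N]$ without such progressions satisfies
\[
\frac{|A|}{N}\ll\begin{cases}\exp(-(\log\log N)^{c}),&k=3,\\ \exp(-(\log\log\log N)^{c_k}),&k\geq4.\end{cases}
\]
These proofs compare the restricted count of progressions with the unrestricted one, with an error $(\log N)^{-c}$. By Behrend's example the normalised unrestricted count in a set of density $\alpha$ can be as small as $\exp(-c\log^2(1/\alpha))$. So no improvement in Szemer\'edi's theorem can take such a comparison below density $\exp(-C\sqrt{\log\log N})$.

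We go beyond every power of $\log N$, for all lengths.

\begin{theorem}[Density bound]\label{main}
Let $k\geq3$ and $N\geq100$. If $A\subseteq[N]$ contains no progression $x,x+(p-1),\dots,x+(k-1)(p-1)$ with $p$ prime, then for some $c_k>0$
\[
|A|\ll_k N\exp\bigl(-(\log\log N)^{1+c_k}\bigr).
\]
\end{theorem}

Summing over dyadic intervals, and using Chebyshev's bound, we obtain the following.

\begin{corollary}
Every set of positive integers with divergent reciprocal sum contains arbitrarily long arithmetic progressions whose common difference is a prime minus one. For large $N$, every set of primes up to $N$ of relative density at least $\exp(-(\log\log N)^{1+c_k/2})$ contains such a progression of length $k$.
\end{corollary}

The primes enter only in the last section. Write $D_k(A)$ for the set of common differences of the $k$-APs in $A$.

\begin{theorem}[Progressions of differences]\label{structure}
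For $k\geq3$ there are $c,C>0$ such that the following holds. Let $L,\ell\geq2$, and let $A\subseteq[N]$ have density at least $e^{-L}$. If
\[
\log\log N\geq CL^{1-c}\log(L+\log\ell),
\]
then $D_k(A)\supseteq\{d,2d,\dots,\ell d\}$ for some $d\geq1$.
\end{theorem}

For fixed density this allows $\ell=\exp((\log N)^{c'})$. It is thus a $k$-term analogue of Bourgain's theorem~\cite{Bo} on long progressions in sumsets.

The proof owes its overall plan to~\cite{OA}. Three ideas come from there: comparing nonnegative nilsequences under shifts, turning a deficit of progressions into a surplus by means of two kernels (see also the summary in~\cite{Xie}), and lifting an increment out of a polynomial level set with additive rank. The increment theorem of~\cite{OA} is stated for progression-free functions, and our sets may contain very many progressions. We therefore prove what we need and quote no result from~\cite{OA}. The quasipolynomial bound of~\cite{OA} presumably holds in Theorem~\ref{main} as well, but we do not obtain it.

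\subsection{Proof outline}

Call a function \emph{poor} if its support violates the conclusion of Theorem~\ref{structure}. This property passes to every affine sub-box. We first show that a poor function of mean $a\geq e^{-L}$ has mean $(1+\eta)a$ with respect to a nonnegative nilsequence of dimension $L^{O(1)}$ (taking $\log\ell\leq L$ for this sketch). Passing to a progression on which the nilsequence is nearly constant divides $\log N$ by $L^{O(1)}$. Since about $L$ increments may be needed, this requires $\log\log N\gg L\log L$, and does not even reach density $1/\log N$.

We therefore merge many increments before passing to a progression. We give an increment two parameters. Its \emph{rank} $d$ determines the length $N^{1/d^{O(1)}}$ of the progressions it produces. Its \emph{complexity} $P$ only determines how large $N$ must be for it to apply. The lifting theorem (Proposition~\ref{lifting}) allows an increment rule to be composed with itself, and the gain, rank and complexity then change roughly by
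\[
(\gamma,d,P)\longmapsto(\gamma^2,\ O(d),\ P^{O(1)}).
\]
After $c\log L$ doublings the gain is $\exp(L^{c'})$, the rank is still $L^{O(1)}$, and $\log P\ll\sqrt L\log L$. Only $L^{1-c'}$ passages to progressions are then needed.

To prove the lifting theorem we sample boxes inside the level sets of $d$ polynomials, and we have to assemble the increments found on these boxes. Each box has directions of medium length and directions of much greater length. The medium directions let us replace the function by a combination of global nilsequences. The long directions let us compare these with the local increment, in the manner of Goursat's lemma, and this does not increase the rank. A mixing estimate then returns from the boxes to a whole level set.

\subsection{Organisation of the paper}

Section~\ref{sec2} contains the equidistribution lemmas. Section~\ref{sec3} proves the comparison and counting results behind a single increment. Section~\ref{sec4} constructs the random boxes and proves the mixing estimate, and Section~\ref{sec5} proves the lifting theorem. In Section~\ref{sec6} we carry out the iteration and deduce Theorems~\ref{structure} and~\ref{main}.

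\subsection{Notation}

We fix $k$ and put $s=k+1$. All polynomials and filtrations have degree at most $s$. Implied constants, and the large constants $C$, may depend on $k$ and on any parameter called fixed. We write $e(x)=e^{2\pi ix}$ and use $\E$ for averages.

Most statements involve a parameter $P\geq2$. A quantity is \emph{controlled} if it is at most $\exp(P^{O(1)})$, and $X\gtrsim1$ means $X\geq\exp(-P^{O(1)})$. A \emph{box} is a set $B=\prod_{i\leq n}[N_i]$. Its \emph{width} is $\min N_i$, and it is \emph{wide} if its width is at least $\exp(P^C)$ for a sufficiently large $C$. A \emph{slice} of $B$ with step $q$ is a subset $S=x+qB'$, where $B'$ is a box. We identify $S$ with $B'$ when convenient. The \emph{cost} of $S$ is $\log(|B|/|S|)$. Up to a relative error $e^{-P}$ there are only a controlled number of slices of cost at most $P$, so we may pigeonhole on them.

A real polynomial has \emph{height} at most $K$ on $B$ if it equals $\phi_1+\phi_2$, where $q\phi_1$ has integer coefficients for some $q\in[K]$ and $|\phi_2|\leq K$ on $B$. Height does not increase on passing to a slice. Conversely, on a wide box, a polynomial of controlled height on a slice of cost $P^{O(1)}$ has controlled height on the box, and so does each of its monomials of top degree.

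\section{Equidistribution of nilsequences}\label{sec2}

\begin{definition}[Niltests]
A filtered nilmanifold $G/\Gamma$ has \emph{complexity} at most $P$ if $\dim G\leq P$ and its Mal'cev basis is $e^P$-rational. A \emph{nilsequence} of complexity at most $P$ is a function $F(g(x)\Gamma)$, where $g$ is a polynomial sequence in such a $G$ and $F\colon G/\Gamma\to[-1,1]$ is $e^P$-Lipschitz. We write $\CT_j(P)$ for the set of functions $1_S\chi$ on $B$, with $S$ a slice and $\chi\geq0$ a nilsequence of degree at most $j$ and complexity at most $P$.
\end{definition}

The complexity does not involve $g$. Polynomial sequences extend to real arguments, so affine changes of variable are harmless. We write $G=G_1\geq G_2\geq\cdots$ for the filtration and $G_{(j)}$ for the lower central series. Subgroups are connected. Rational subgroups, homomorphisms and elements always have controlled rationality, and \emph{bounded} elements have controlled coordinates.

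We use the standard quantitative facts about Mal'cev coordinates~\cite{GT-orbits,Leng,LSS}. The usual operations on rational subgroups preserve control, and so does passing to a lattice of controlled index. A rational subnilmanifold is embedded with controlled distortion. A Lipschitz function is approximated uniformly, to accuracy $e^{-P}$, by a controlled number of its Fourier components along a rational central torus.

We say that $g$ \emph{factors through} a rational subgroup $G'$ on $B$ if $g=\epsilon g'\gamma$, where the polynomial sequences $\epsilon$, $g'$, $\gamma$ are respectively bounded on $B$, valued in $G'$, and rational. If some horizontal characters $\eta_i\colon G\to\R$ have controlled size and each $\eta_i\circ g$ has controlled height, then $g$ factors through $\bigcap\ker\eta_i$. To see this, lift the bounded and rational parts of $(\eta_i\circ g)_i$ to $G$; compare~\cite[Lemma A.1]{Leng}. Given a factorisation, we can \emph{freeze} it. This means partitioning $B$ into slices of cost $P^{O(1)}$, on each of which $g(x)\Gamma$ is within a prescribed distance $\exp(-P^{O(1)})$ of $\epsilon_0g'(x)\gamma_0\Gamma$, for fixed bounded $\epsilon_0,\gamma_0$ with $\gamma_0$ rational.

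\begin{theorem}[Leng--Sah--Sawhney]\label{inverse}
Let $B$ be a wide box of fixed dimension, let $1\leq j\leq s$, and let $v\colon B\to[-1,1]$. If $\|v\|_{U^{j+1}}\geq e^{-P}$, then $|\E v\chi|\gtrsim1$ for a nilsequence $\chi$ of degree $j$ and complexity $P^{O(1)}$. Conversely, if $|\E vT|\geq e^{-P}$ for some $T\in\CT_j(P)$, then $\|v\|_{U^{j+1}}\gtrsim1$. The norm may be that of the box or that of the group $\prod\Z/N_i\Z$.
\end{theorem}

\begin{proof}
For intervals these are~\cite[Theorem 1.2]{LSS} and its converse~\cite[Appendix B]{LSS}. The first extends to boxes by a Freiman embedding into $\Z$. The proof of the converse, by vertical Fourier expansion and differencing, is the same in any fixed dimension. The two norms are comparable for functions supported on a small sub-box, and cutoffs to slices are removed by Fourier expansion.
\end{proof}

\begin{theorem}[Leng]\label{leng}
Let $B$ be a wide box of dimension at most $P$. Let $G/\Gamma$ have step at most $j$ and complexity at most $P$. Let $F$ have Lipschitz norm at most $e^P$ and satisfy $F(zy)=e(\xi(z))F(y)$ for $z\in G_{(j)}$. If $|\E_B1_SF(g\Gamma)|\geq e^{-P}$ for a slice $S$, then there are at most $P$ horizontal characters $\eta_i$ of controlled size such that each $\eta_i\circ g$ has controlled height on $B$ and $\xi$ vanishes on $(\bigcap\ker\eta_i)_{(j)}$.
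\end{theorem}

\begin{proof}
For intervals this is the main theorem of~\cite{Leng}; see also~\cite[Section 5]{LSS}. For $j=1$ it amounts to Weyl's inequality: $|\E_Be(\phi)|\gtrsim1$ forces $\phi$ to have controlled height. This is standard in fixed dimension~\cite{GT-orbits}. In dimension at most $P$, each of the $P^{O(1)}$ monomials of top degree involves at most $s$ variables. We fix the other variables to bound its height, pass to a slice where all these monomials are nearly constant modulo $1$, and induct on the degree.

In general, take $S=B$ and restrict to random lines $x+[T]y$, with $T$ large but controlled and $y_i\in[N_i/T^2]$. The function is biased on a proportion $\gtrsim1$ of the lines, and we may assume that the characters are the same for all of these. Neither this proportion nor the heights depend on $T$. For $\phi=\eta_i\circ g$ there are thus $q,K$, bounded independently of $T$, such that $q(\phi(x+y)-\phi(x))$ is within $K/T$ of an integer for at least a proportion $1/K$ of the pairs $(x,y)$. By the Erd\H{o}s--Tur\'an and Weyl inequalities $\phi(x+y)-\phi(x)$ has controlled height. Hence so does $\phi$.
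\end{proof}

In the next three lemmas $B$ is wide, of dimension at most $P$, and all data have complexity at most $P$.

\begin{lemma}[Central characters]\label{central}
Let $g$ be a polynomial sequence in $G$, and let $Z$ be a rational normal subgroup. For $i\leq P$, let $\pi_i$ be a rational homomorphism from $G$ onto the group of a nilmanifold, with $\pi_i(Z)$ central. Let $F_i$ be a function on that nilmanifold with $F_i(\pi_i(z)y)=e(\xi_i(z))F_i(y)$, where $\xi_i\colon Z\to\R$ is a homomorphism. If $|\E1_{S_i}F_i(\pi_ig)|\geq e^{-P}$ for some slices $S_i$, then $g$ factors through a subgroup $G'$ with $G'\cap Z=\bigcap\ker\xi_i$.
\end{lemma}

\begin{proof}
We induct on the largest step $j$ of the groups $\pi_i(G)$. If $j=1$, we may replace $F_i$ by one of its Fourier modes. This gives a character of $G$ that extends $\xi_i$ and has controlled height along $g$. Take $G'$ to be the joint kernel.

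If $j\geq2$, replace $F_i$ by a biased Fourier component along $\pi_i(G)_{(j)}$. This keeps the frequency $\xi_i$. Apply Theorem~\ref{leng} for each $i$ and let $G^\dagger$ be the joint kernel in $G$ of all the characters obtained. Then $g$ factors through $G^\dagger Z$. As $\pi_i(Z)$ is central, $F_i$ is invariant under the central group $\pi_i(G^\dagger Z)_{(j)}=\pi_i(G^\dagger)_{(j)}$. Freeze the factorisation, and for each $i$ choose a slice on which the bias persists. We obtain the hypotheses of the lemma for $G^\dagger Z$, with the same $\xi_i$ and with groups of step at most $j-1$.
\end{proof}

The next lemma averages out the part of an orbit that a given family of nilsequences does not see. The family may be arbitrarily large.

\begin{lemma}[Common factor]\label{goursat}
Let $h$ be a polynomial sequence on a nilmanifold $H/\Gamma_H$, let $H^\circ$ be a rational normal subgroup, and let $\CD$ be a family of nilsequences. There are at most $P$ members of $\CD$, with product orbit $g$ on $G/\Gamma$, and a factorisation $(g,h)=\epsilon g^*\gamma$ through some $G^*\leq G\times H$, with the following property. Put $H^*=G^*\cap H^\circ$. For an $e^P$-Lipschitz $F\colon H/\Gamma_H\to[0,1]$, regarded as a function on $G\times H$, let
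\[
\overline F(x)=\E_{z\in H^*}F(\epsilon(x)g^*(x)z\gamma(x)),
\]
the average being over a period. Then for all such $F$, all $\chi\in\CD$ and all slices $S$,
\begin{equation}\label{eq:goursat}
\bigl|\E_B1_S\bigl(F(h\Gamma_H)-\overline F\bigr)\chi\bigr|\leq e^{-P}.
\end{equation}

Suppose that $H^\circ=H$. Then we may shrink the lattice in each factor of $G$ so that the following holds on every frozen slice. The point $g(x)\Gamma$ is close to a subnilmanifold $y_0J\Gamma$, where $y_0$ is bounded and $J\cong G^*/H^*$ is rational. The value $\overline F(x)$ is close to $F^*(g(x)\Gamma)$, where $F^*\geq0$ has controlled Lipschitz norm and is given on $y_0J\Gamma$ by $yH^*\mapsto\E_zF(\epsilon_0yz\gamma_0)$.
\end{lemma}

\begin{proof}
By descending induction on $j$ we prove~\eqref{eq:goursat} with $H^*_j=G^*\cap H^\circ\cap H_j$ in place of $H^*$ and with error $(s+1-j)e^{-P}/s$. For $j=s+1$ take $G^*=H$.

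Suppose that the claim holds for $j+1$, and put $Z=G^*\cap H^\circ\cap H_j$. Then $Z/H^*_{j+1}$ is central in $G^*/H^*_{j+1}$. On each frozen slice the current average of $F$ is a function on the latter group, which we expand along $Z/H^*_{j+1}$. Call a frequency $\xi$ \emph{relevant} if for some $F$, $\chi$ and $S$ a component of frequency $\xi$ contributes more than $\delta$ to the correlation with $1_S\chi$. Here $\delta\gtrsim1$ is so small that the other components contribute at most $e^{-P}/2s$ in total.

Choose a basis $\xi_1,\dots,\xi_r$ of the span of the relevant frequencies from among them, and adjoin to $G$ the nilmanifolds of the corresponding $\chi_i$. By Lemma~\ref{central}, the enlarged orbit factors through a new group $G^*$ that meets $Z$ in $\bigcap\ker\xi_i\supseteq H^*_{j+1}$. This intersection is normal in the old group, so its leaves are the same in the old and new factorisations. Averaging over it removes only irrelevant components. This completes the induction.

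If $H^\circ=H$, then $H^*$ is the kernel of the projection $\pi\colon G^*\to G$. There is a lattice $\Delta$ of controlled index in $G^*$ under which all the functions $y\mapsto F(\epsilon_0y\gamma_0)$ are invariant. Shrink $\Gamma$ until $\pi(G^*)\cap\gamma_0\Gamma\gamma_0^{-1}\subseteq\pi(\Delta)$ for every value $\gamma_0$ of the $G$-component of $\gamma$, and freeze. The average over $H^*$ is then a function on the embedded subnilmanifold $\epsilon_0\pi(G^*)\gamma_0\Gamma$, and we extend it to a Lipschitz function on $G/\Gamma$. Take $J=\gamma_0^{-1}\pi(G^*)\gamma_0$.
\end{proof}

\begin{lemma}[Equidistribution on slices]\label{slices}
Given a polynomial sequence $g$ on $G/\Gamma$, one can partition $B$ into slices $V$ of cost $P^{O(1)}$, of approximately the same shape as $B$, such that
\[
|\E_{S}F(g\Gamma)-\E_VF(g\Gamma)|\leq e^{-P}
\]
for every $F$ of Lipschitz norm at most $e^P$ and every slice $S$ of $V$ of cost at most $P$.
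\end{lemma}

\begin{proof}
We induct on the step $j$, the trivial group being the base case. Let $K$ be a large controlled number. For a slice $V$, let $G_V$ be the joint kernel of all horizontal characters of size at most $K$ that have height at most $K$ along $g$ on $V$. This group can only shrink when $V$ does.

Given $V$, factor $g$ through $G_V$, freeze, and apply the induction hypothesis to $G_V/(G_V)_{(j)}$. Let $V'$ be one of the resulting slices. Suppose that $G_{V'}=G_V$. By Theorem~\ref{leng}, the components of $F$ along $G_{(j)}$ that are not invariant under $(G_V)_{(j)}$ have small mean on every slice of $V'$ of cost at most $P$. The remaining components are covered by the induction hypothesis, so $V'$ is as required. If $G_{V'}\neq G_V$, we repeat the procedure on $V'$. This happens at most $P$ times in succession, always with the same $K$, and the costs add.
\end{proof}

Finally we record the usual Hahn--Banach decomposition; compare~\cite{Go}.

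\begin{lemma}\label{HB}
Let $\|\cdot\|$ be a seminorm on real functions on $B$ with $\|v\|\leq2\E|v|$. Suppose that every $1$-bounded $v$ with $\|v\|\geq\delta^2/2$ has correlation at least $\eta$ with a member of a family $\CD$ of $1$-bounded functions. Then for every $1$-bounded $u$ there is $u_1=\sum_{i\leq r}c_i\chi_i$, with $\chi_i\in\CD$, such that $\|u-u_1\|\leq2\delta$, $\sum|c_i|\leq1/\eta$ and $r\ll(\delta\eta)^{-2}$.
\end{lemma}

\begin{proof}
Suppose that $u$ is not within $\delta$ of the convex hull of $\pm\CD/\eta$. Then there is $D$ with $\E vD\leq\|v\|$ for all $v$, and with $\E uD>\delta+\eta^{-1}\sup_\chi|\E\chi D|$. We have $|D|\leq2$ and $\|D/2\|\geq\E D^2/2\geq\delta^2/2$. So the supremum is at least $2\eta$, contradicting $\E uD\leq2$. Random sampling bounds $r$.
\end{proof}

\section{Comparison and counting}\label{sec3}

In this section $B$ is a wide box of fixed dimension with prime sides, which we also regard as the group $\prod\Z/N_i\Z$, and $0<\eps<1$ is fixed. We write
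\[
f\preceq_{j,P}f'\quad\text{if}\quad\E(f-f')T\leq e^{-P}\text{ for all }T\in\CT_j(P).
\]

\subsection{The linear case}

We use the following form of the argument of Kelley and Meka~\cite{KM}. It is the combination of the H\"older, unbalancing and sifting steps on Bohr sets in~\cite{BS}, with the radius bound of~\cite[Theorem 5.4]{SS}. The two sets are separated by the Cauchy--Schwarz inequality on the Fourier side.

\begin{theorem}[Kelley--Meka, Bloom--Sisask]\label{KMB}
There is $\eta=\eta(\eps)>0$ with the following property. Let $\CB$ be a regular Bohr set of rank $r$, and let $E_1,E_2\subseteq\CB$ have densities $\alpha_1,\alpha_2\geq e^{-P}$. Let $\CB'$ be a regular dilate of $\CB$ by a factor at most $e^{-CP}/r$. Then either
\[
\#\{(x,y)\in E_1\times E_2:x+y=z\}=(1\pm\eps/4)\alpha_1\alpha_2|\CB|
\]
for all but a proportion $e^{-P}$ of $z\in\CB'$, or some $E_i$ has density at least $(1+\eta)\alpha_i$ on a translate of a \emph{child} of $\CB'$. A child is a regular Bohr set obtained by adjoining at most $P^C$ frequencies and dividing the radius by at most $e^{P^C}r^C$.
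\end{theorem}

\begin{proposition}\label{linear}
Let $f,f',\varphi\colon B\to[0,1]$ with $f\preceq_{1,P^C}f'$, and put $u=f-(1+\eps)f'$. Then $\E_xu(x)\varphi(x+h)\leq e^{-P}$ for all but a proportion $e^{-P}$ of $h$.
\end{proposition}

\begin{proof}
We decompose two sets simultaneously into spread pieces, as in~\cite{KLM,JLLOS}. Call a quantity \emph{tiny} if it is at most $e^{-C_1P}$ for a large $C_1$, and use Theorem~\ref{KMB} with $C_1P$ in place of $P$. Write $\CB^\flat$ for a regular dilate of $\CB$ by a factor comparable to $e^{-CC_1P}/r$. We count it as a child of $\CB$. Every Bohr set below descends from the whole group in $P^{O(1)}$ generations. The mean of $f-f'$ on any translate of it is therefore at most a tiny quantity.

Suppose that the conclusion fails. Averaging over the level sets of $\varphi$, we find sets $E,E'$, each contained in a translate of a regular Bohr set $\CB$, such that
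\begin{equation}\label{eq:score}
\sum_{x\in E,\ y\in E'}u(x+y)\geq\lambda|E||E'|+\mu|\CB|^2 .
\end{equation}
Initially $\CB=B$ and $\lambda=\mu=e^{-2P}/2$. We show that~\eqref{eq:score} implies the same statement with $((1+c)\lambda,c\mu)$ on a descendant of generation $O(P^2)$. As $u\leq1$, this gives a contradiction after $O(P)$ steps. Throughout, the densities $\alpha,\alpha'$ of $E,E'$ are at least $\mu\geq e^{-O(P)}$.

Say that a subset of a translate of a Bohr set is \emph{$t$-spread} if its density increases by a factor at most $1+\eta/10$ on all translates of all descendants of generation at most $t$. Repeated increments find a $t$-spread piece of any set of density $e^{-O(P)}$ within $O(tP)$ generations. Remove $CP$-spread pieces $E_i$ from $E$ until at most half of $E$ remains. Each $E_i$ has density $\alpha_i\geq\alpha/2$ in a translate of some $\CB_i$. For each $i$, remove in the same way $3$-spread pieces $E'_{ij}$ from $E'$, starting the increments from translates of $\CB_i^\flat$. Each has density $\alpha_{ij}\geq\alpha'/4$ in a translate of some $\CB_{ij}$.

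Fix $i,j$ and put $\CB^*=\CB_{ij}^\flat$. Call $(x_0,y_0)$ \emph{full} if $E_i$ has density at least $(1-3\eta/10)\alpha_i$ on $x_0+\CB^*$, and $E'_{ij}$ has density at least $(1-3\eta/10)\alpha_{ij}$ on $y_0+\CB^*$. By spreadness and averaging there are at least $|\CB_i||\CB_{ij}|/4$ full pairs. For each of them spreadness excludes the second alternative of Theorem~\ref{KMB}. Define a weight with values in $[0,1]$ by
\[
\omega(x,y)=\frac{\#\{(x_0,y_0)\text{ full}:\ x-x_0,\ y-y_0\in\CB^*,\ x+y-x_0-y_0\in\CB^{*\flat}\}}{|\CB^*||\CB^{*\flat}|}.
\]
The first alternative shows that the sum of $\omega$ over $E_i\times E'_{ij}$ is $\gg|E_i||E'_{ij}|$. Since $(1-\eps/4)(1+\eps)\geq1+\eps/4$, it also shows that the sum of $\omega(x,y)u(x+y)$ is at most a tiny multiple of $|\CB_i||\CB_{ij}|$.

Subtract all these weights from $1_{E\times E'}$. This removes a fixed proportion of the mass, and decreases the left side of~\eqref{eq:score} by at most $\mu|\CB|^2/2$. The remainder is a sum of weighted product sets: the products involving the parts of $E$ or $E'$ that were left over, and the sets $E_i\times E'_{ij}$ with weights $1-\omega$. The products of Bohr sets containing them have total size $O(|\CB|^2)$. Each weight changes by a tiny amount under shifts in $\CB''=\CB^{*\flat\flat}$; for the leftover terms take any sufficiently narrow descendant as $\CB''$. So each term is, up to a tiny error, a nonnegative combination of its restrictions to products of translates of $\CB''$. By averaging, one restriction satisfies~\eqref{eq:score} with $((1+c)\lambda,c\mu)$.
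\end{proof}

\subsection{Higher degrees}

\begin{proposition}[Shift comparison]\label{shift}
Let $1\leq j<s$, and let $f,f',\varphi\colon B\to[0,e^P]$ with $f\preceq_{j+1,P^C}f'$. Write $\varphi_h=\varphi(\cdot+h)$. Then $f\varphi_h\preceq_{j,P}(1+\eps)f'\varphi_h$ for all but a proportion $e^{-P}$ of $h$.
\end{proposition}

\begin{proof}
We may assume that the functions are bounded by $1$. Put $u=f-(1+\eps)f'$, and suppose that $\E u\varphi_hT_h>e^{-P}$, with $T_h\in\CT_j(P)$, for a proportion $e^{-P}$ of $h$. The Cauchy--Schwarz inequality gives
\[
\E_h\|v\varphi_h\|_{U^{j+1}}^{2^{j+1}}\leq\bigl(\|v\|_{U^{j+2}}\|\varphi\|_{U^{j+2}}\bigr)^{2^{j+1}}.
\]
By Theorem~\ref{inverse}, Lemma~\ref{HB} therefore applies to the seminorm $\E_h\sup_{T\in\CT_j(P)}|\E v\varphi_hT|$. It replaces $u$ by a controlled combination $u_1$ of nilsequences $\chi$ of degree $j+1$. A second application replaces $\varphi$ by a controlled combination $\varphi_1$ of nilsequences $\chi'$ of degree $j+1$. After discarding half of our shifts, we have
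\begin{equation}\label{eq:replace}
|\E(u\varphi_h-u_1\varphi_{1,h})T|\leq e^{-P}/8\qquad\text{for all }T\in\CT_j(P).
\end{equation}

Write $T_h=1_SF$, and apply Lemma~\ref{goursat} to the orbit underlying $F$, with $H^\circ=H$. Take for $\CD$ the products $\chi(x)\chi'(x+h-w)$, where $w$ runs over the $O(1)$ vectors that can reduce $x+h$ into $B$. For fixed $z$ the sequence $\epsilon g^*z\gamma$ is polynomial. Hence $1_S\overline F$ is an average of members of $\CT_j(P)$, and~\eqref{eq:replace} applies to it. Using~\eqref{eq:replace} twice and~\eqref{eq:goursat} once, we get $\E u\varphi_h1_S\overline F\geq e^{-P}/2$.

On each frozen slice, $\overline F$ is close to a nonnegative Lipschitz function of $P^{O(1)}$ of the orbits underlying $u_1$ at $x$ and $\varphi_1$ at $x+h$. A partition of unity approximates it by a controlled nonnegative combination of products $T'(x)\varphi'(x+h)$, with $T'\in\CT_{j+1}(P^{O(1)})$ and $0\leq\varphi'\leq1$. These are drawn from a list of controlled length that does not depend on $h$. So for one such product we have $\E_x(uT')(x)(\varphi\varphi')(x+h)\gtrsim1$ for a proportion $\gtrsim1$ of $h$. This contradicts Proposition~\ref{linear}, applied to $fT'$ and $f'T'$.
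\end{proof}

\begin{proposition}[Counting]\label{counting}
There is $\eta_0>0$, depending only on $k$, such that the following holds. Let $0\leq f\leq e^P$, $f\preceq_{s,P^C}1$ and $\E f\geq1-5\eta_0$. Then $\E_x\prod_{j=1}^kf(x+jd)>0$ for all but a proportion $e^{-P}$ of $d$.
\end{proposition}

\begin{proof}
Let $\eps$ be small in terms of $k$, and let $t\asymp P/\eps$ be even. For $r\leq k$ and $\Omega\subseteq[t]^r$, put $f_\Omega(x)=\prod_{\omega\in\Omega}f(x+h_{1\omega_1}+\dots+h_{r\omega_r})$. We claim that $f_\Omega\preceq_{s-r,P_r}(1+\eps)^{r|\Omega|}$ for all but a proportion $e^{-P_r}$ of the shifts, where $P_0\geq P_1\geq\cdots$ are suitable powers of $P$. Indeed, $f_\Omega$ is a product of independent translates of at most $|\Omega|$ functions of the same kind with $r-1$ in place of $r$. Proposition~\ref{shift} replaces these by constants one at a time. In particular,
\begin{equation}\label{eq:grid}
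\E_{x,h}f_\Omega(x)\leq(1+\eps)^{2k|\Omega|}.
\end{equation}

Let $f_0$ be the indicator of a set of density at least $e^{-P}$, normalised to have mean $1$. For $I\subseteq[k]$ put $\Lambda_I=\E_{x,d}f_0(d)\prod_{j\in I}f(x+jd)$. It suffices to prove $\Lambda_I=1+O_k(\eps+\eta_0)$, which we do by induction on $|I|$. This is clear for $|I|\leq1$. Otherwise take two elements of $I$, which we call $1$ and $2$. Substitute $d=\sum_{i\in I}y_i$ and $x=y_0-\sum_{i\in I}iy_i$. Then the factor $f_j$ with index $j\in I\cup\{0\}$ depends on every variable except $y_j$.

Put $v_\pm(a)=(2+a,\pm\sqrt2(a-1))\in\R^2$, and
\[
\kappa_+=v_+(f_1)\cdot v_+(f_2)=6+3f_1f_2,\qquad
\kappa_-=v_+(f_1)\cdot v_-(f_2)=2+4f_1+4f_2-f_1f_2 .
\]
We claim that
\begin{equation}\label{eq:kernel}
\Bigl|\E\,\kappa_\pm\prod_{j\neq1,2}f_j\Bigr|\leq9+O_k(\eps).
\end{equation}
By induction, the two signs give the upper and the lower bound for $\Lambda_I$.

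To prove the claim, eliminate the factors $f_j$ with $j\neq1,2$ in turn, starting with $f_0$. Each time use H\"older's inequality with exponent $t$, which makes $t$ copies of $y_j$. After $i$ steps the factor $W$ to be eliminated is a product of $t^i$ copies of $f_j$. By~\eqref{eq:grid},
\[
\|W\|_{t/(t-1)}\leq(\E W)^{1-1/t}\|W\|_\infty^{1/t}\leq(1+O_k(\eps))^{t^i}.
\]
Let $r=|I|-1$. Up to a factor $1+O_k(\eps)$, the left side of~\eqref{eq:kernel} is thus at most the $t^r$-th root of $\E\prod_{\omega\in[t]^r}\kappa_\pm(y_1,y_2,y^\omega)$, where $y^\omega$ runs over the grid of copied variables. For a fixed grid, the average over $y_1,y_2$ is the inner product of $\E_{y_2}\bigotimes_\omega v_+(f_1)$ and $\E_{y_1}\bigotimes_\omega v_\pm(f_2)$. For either sign, both vectors have mean square norm
\[
\E\prod_{\omega\in[t]^r}\bigl(6+3f(y+h_\omega)f(y'+h_\omega)\bigr),\qquad h_\omega=h_{1\omega_1}+\dots+h_{r\omega_r}.
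\]
All coefficients here are positive, so~\eqref{eq:grid} bounds this by $(9+O_k(\eps))^{t^r}$. The Cauchy--Schwarz inequality gives~\eqref{eq:kernel}.
\end{proof}

\section{Random boxes in polynomial level sets}\label{sec4}

\subsection{Regular systems}

\begin{definition}[Regular system]
An \emph{$(X,R)$-regular system} in $\R^d$ on $B$ consists of the following data for each monomial $x^I$ with $1\leq|I|\leq s$: a rational subspace $W_I\leq\R^d$ whose lattice $\CL_I=W_I\cap\Z^d$ has covolume at most $X^d$, and a polynomial $\theta_I\colon\Z^n\to W_I$ equal to $\alpha_Ix^I$ plus terms of lower degree. We require that $\xi(\alpha_I)x^I$ has height greater than $R$ on $B$ for every nonzero $\xi$ in the dual lattice $\CL_I^*$ with $|\xi|\leq X$. We write $W$, $\CL$, $\theta$ for the direct sums over $I$.
\end{definition}

\begin{lemma}\label{regular}
Let $B$ have fixed dimension, let $\phi\colon\Z^n\to\R^d$ be a polynomial, and let $d\leq P$ and $2\leq X\leq R\leq e^P$. If $B$ is wide, it can be partitioned into slices of cost $P^{O(1)}$ on each of which $\phi=\sum_I\theta_I+\phi_0+O(1/X)$. Here $(\theta_I)$ is $(X,R)$-regular on the slice, and the nonconstant coefficients of $\phi_0$ are integral.
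\end{lemma}

\begin{proof}
Start with $W_I=\R^d$ and the monomials of $\phi$. Suppose that regularity fails for $I$ and $\xi$. Replacing $\xi$ by a primitive vector, we still have that $\xi(\alpha_I)x^I$ has controlled height. Choose a bounded $v\in\CL_I$ with $\xi(v)=1$, and replace $\theta_I$ by $\theta_I-v\xi(\theta_I)$ and $W_I$ by $\ker\xi$. This multiplies the covolume by $|\xi|\leq X$. Pass to slices on which $v\xi(\alpha_I)x^I$ is an integral polynomial plus a constant plus a very small error. The rest of $v\xi(\theta_I)$ has degree less than $|I|$. Distribute its monomials among the polynomials $\theta_{I'}$ with $|I'|<|I|$, resetting their spaces to $\R^d$.

Each step decreases the vector of total dimensions in degrees $s,s-1,\dots,1$ lexicographically. So there are $O(d+1)^s$ steps. The thresholds $X,R$ do not change, and the costs add.
\end{proof}

Fix parameters $m,M,\sigma$, and put
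\[
Y=M^{4s},\qquad X=Y^5,\qquad R=\exp((\log M)^C).
\]
Take an $(X,R)$-regular system on a box $B$ of width at least $R$. We consider affine maps $\psi(t)=x+t_1b_1+\dots+t_mb_m$ on $[M]^m$. Here $x\in B$, and each $b_i$ ranges over a box whose $j$-th side is within a factor $2$ of $\sigma N_j/M$. Let $c_{I,I'}(\psi)\in W_I$ be the coefficient of $t^{I'}$ in $\theta_I\circ\psi$, for $|I'|\leq|I|$.

On $W_I$ take the product, in orthonormal coordinates, of Fej\'er kernels with Fourier support $[-Y,Y]$. Let $\kappa_I$ be its $\CL_I$-periodisation, normalised to have mean $1$. The \emph{$(m,M,\sigma)$-sampler} gives $\psi$ probability proportional to
\[
w(\psi)=\prod_I\prod_{I'\neq0}\kappa_I(c_{I,I'}(\psi)).
\]
This is a trigonometric polynomial in the $c_{I,I'}$, with coefficients in $[0,1]$. We allow $d=0$, in which case $w=1$ and the sampler is \emph{uniform}. Functions on $B$ are extended by zero.

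We also need weights describing level sets. Cut $B$ into nearly equal sub-boxes, called \emph{blocks}. A \emph{cell weight} of modulus $q$ is a function
\[
\beta(x)=\frac{|B|}{|B'|}1_{B'}(x)\cdot q^n1_{x\equiv z\ (\mathrm{mod}\ q)}\cdot\kappa^{(q)}(y-\theta(x)),
\]
where $B'$ is a block, $z\in\Z^n$, $y\in W$, and $\kappa^{(q)}$ is the kernel as above on $W/q\CL$ with $Y^2$ in place of $Y$.

\begin{lemma}[Mixing]\label{mixing}
Let $n,m,d\leq P$, with $n$ fixed unless $d=0$. Let $e^{-P}\leq\sigma\leq1$ and $M\geq\exp(P^C)$. There are a controlled $Q$ and a partition into blocks of cost $(\log M)^{O(1)}$ such that the following holds for $F\colon B\to[0,1]$ and every slice $S$ of $[M]^m$ of cost at most $P$. If $d=0$, the blocks have cost $P^{O(1)}$, independently of $M$.
\begin{enumerate}[(i)]
\item For each $t\in[M]^m$, the expectation of $F(\psi(t))$ is the same as for the uniform sampler, up to an error $\exp(-(\log M)^{C'})$. Here $C'$ is as large as we please if the constant in $R$ is large. With probability $1-O(1/M)$, every $c_{I,I'}$ with $I'\neq0$ is within $M^{-s-1}$ of $\Z^d$.
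\item Let $m$ exceed a large absolute constant. If $\E F\beta\leq\lambda$ for all cell weights of modulus at most $Q^2$, then with probability at least $1-e^{-P}$
\[
\E_{t\in S}F(\psi(t))\leq(1+2^{-m/4})\lambda+e^{-P}.
\]
\item Let $m$ be as in \textup{(ii)} and let $d=0$. If $|\E(F-\lambda)\beta|\leq Q^{-3}$ for all those cell weights, then $|\E_{t\in S}(F-\lambda1_B)(\psi(t))|\leq e^{-P}$ with probability at least $1-e^{-P}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $\E_\psi$ is the uniform average, and \emph{negligible} means at most $\exp(-(\log M)^{C'})$. The sum $\|\widehat w\|_1$ of the coefficients of $w$ is $\exp((\log M)^{O(1)})$, independently of $R$. Write $c(\psi)\in\mathbf W$ for the vector of all the $c_{I,I'}$, and $\mathbf L$ for the lattice in $\mathbf W$. Put
\[
D=\dim\mathbf W,\qquad \delta=e^{-P},\qquad K=C^{D+1}/\delta,\qquad Q=(K^P/\delta)^{10}.
\]
The blocks have relative side length about $\sigma/(Q^{30}\|\widehat w\|_1)$.

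The leading part of $c_{I,I'}$ is $\alpha_I$ times a nonzero form in the entries of $\psi$. Different pairs $(I,I')$ involve disjoint sets of monomials. By regularity and Weyl's inequality, every nontrivial character of $(\psi\bmod q,\ c(\psi)\bmod q\mathbf L)$ with $q\leq Q^2$ and frequency $O(DY^4)$ therefore has negligible mean. This holds on any sub-box of the parameter space of cost $(\log M)^{O(1)}$. The same is true of $(x\bmod q,\ \theta(x)\bmod q\CL)$ on a block. In particular $\E_\psi w=1$ up to a negligible error. Also $\E_\psi w\cos(2\pi y)\geq1-O(d/Y)$ for each coordinate $y$ of each $c_{I,I'}\in\R^d$ with $I'\neq0$. This gives the second part of (i).

\smallskip
\textbf{Step 1: pairs of points.} Let $t\neq t'$, let $r=\gcd(t-t')$, and let $F_1,F_2$ be bounded by $Q^3$. We claim that, up to a negligible error,
\begin{equation}\label{eq:pairs}
\E_\psi wF_1(\psi(t))F_2(\psi(t'))=\sum_\xi a_\xi\,\E_\psi\bigl(F_1e(\xi\theta)\bigr)(\psi(t))\,\bigl(F_2e(-\xi\theta)\bigr)(\psi(t')),
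\end{equation}
where $\xi\in r^{-1}\CL^*$, $|\xi|\ll dY$, $|a_\xi|\leq1$ and $a_0=1$.

A character in $w$ has the form $e(\sum_Il_I(\theta_I\circ\psi))$. Here $l_I$ is an integral functional on $W_I$-valued polynomials of degree at most $|I|$, vanishing on constants. Suppose that every $l_I$ kills the polynomials vanishing at both $t$ and $t'$. Then $l_I(p)=\xi_I(p(t)-p(t'))$. Testing on linear $p$ gives the stated conditions on $\xi$, and we have a term of~\eqref{eq:pairs}.

Otherwise take $I$ of largest degree for which this fails, and absorb into $F_1,F_2$ all the $l_{I''}$ for which it holds. If $|I|\geq2$, the polynomials vanishing at $t$ and $t'$ are spanned by multiples of $pp'$, where $p$ and $p'$ are translated coordinate functions vanishing at $t$ and $t'$ respectively. Choose $p,p'$ so that $l_I$ is nonzero on a monomial multiple of $pp'$. Replace $\psi$ by $\psi+yp+y'p'$, with $y,y'$ in small boxes, and apply the Cauchy--Schwarz inequality twice to remove $F_1$ and $F_2$. The remaining phase has a top coefficient that is a bounded nonzero multiple of some $\xi(\alpha_I)$ with $0<|\xi|\leq X$, so its mean is negligible. If $|I|=1$, average instead along $\psi+yp$, with $p$ affine and vanishing at both points. This proves~\eqref{eq:pairs}.

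Now suppose that $r\leq Q$ and $|t-t'|\geq M/Q^{10}$. Every $z\in r\Z^n$ of the size of a block can be written as $\sum(t_i-t_i')z_i$ with $z_i$ very small compared with the range of $b_i$. So the uniform law of $(\psi(t),\psi(t'))$ is almost invariant under independent shifts by such $z$. At a total cost $O(Q^{-10})$, we may therefore replace both factors on the right of~\eqref{eq:pairs} by their means over the residue classes modulo $r$ in each block. Taking $F_2=1$ and a suitable $t'$ leaves only $\xi=0$. For this purpose we may use blocks of cost $(\log M)^{2C'}$, which makes the cost negligible and proves (i).

\smallskip
\textbf{Step 2: an approximation.} Let $F_q(B';z,y)=\E F\beta$ for the cell weight with these parameters, and put $F_q(x)=F_q(B';x,\theta(x))$ for $x\in B'$. Then $|F_q|\leq2$. Define
\[
F^*_q=\sum_{q'\mid q}\mu(q/q')F_{q'},\qquad F^\sharp=\sum_{q\leq Q}F_q^*,\qquad F^\flat=F-F^\sharp .
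\]
On a block, consider the characters $e(\zeta\cdot x+\xi\theta(x))$ with $\zeta\in(\Q/\Z)^n$ and $\xi\in\Q\CL^*$. The \emph{order} of such a character is the least $q$ for which $q\zeta$ and $q\xi$ are integral. The characters that occur are orthonormal up to negligible errors. The function $F^*_q$ is the part of the Fourier expansion of $F$ of order $q$, damped by a multiplier which is $1+O(d^2/Y)$ for $|\xi|\ll dY$.

By Step 1 and Bessel's inequality, $\E_\psi wF^\flat(\psi(t))F^\flat(\psi(t'))\ll Q^{-10}$ for the pairs considered there. For large $m$ the other pairs form a proportion $O(Q^{-10})$ of $S^2$, and $F^\flat\ll Q^2$. Hence
\begin{equation}\label{eq:L2}
\E_\psi w\,\bigl|\E_{t\in S}F^\flat(\psi(t))\bigr|^2\leq1/Q.
\end{equation}
This did not use the sign of $F$. Applied to $F-\lambda1_B$, it gives (iii).

\smallskip
\textbf{Step 3: the upper tail.} Suppose that the inequality in (ii) fails on a set $\CE$ of probability greater than $\delta$. By~\eqref{eq:L2} we may halve $\CE$ and assume that $|\E_tF^\flat(\psi(t))|\leq\delta/4$ on it. Cut the parameter box into very small pieces. After halving $\CE$ again, we may assume that the piece containing $\psi\in\CE$ determines the block $B_t$ containing $\psi(t)$, for all but a proportion $Q^{-3}$ of $t\in S$.

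Let $\square\subset\mathbf W$ be a cube of side $Y^{-4}$, and let $v$ be its Haar measure in $\mathbf W/\mathbf L$. The function $y\mapsto\sup_{y+\square}w$ has mean $O(1)^D$. So for some piece and some $y\in\mathbf W$, the set $\CE'$ of those $\psi\in\CE$ in the piece with $c(\psi)\in y+\square+\mathbf L$ has relative density $\gg\delta v/O(1)^D$ in the piece. For $\psi\in\CE'$ write $c(\psi)\in y+\square+l$ with $l\in\mathbf L$, and put $b=(\psi,l)$. We regard $y$ and $b$ as polynomials in $t$, with values in $W$ and $\Z^n\times\CL$. Majorise $1_\square$ by a Fej\'er kernel and use equidistribution. This shows that, for $q\leq Q^2$, the law of $b\bmod q$ on $\CE'$ has density at most $K$ with respect to the uniform law.

Choose $q_0\leq Q^2$ and a residue class modulo $q_0$ to maximise $q_0^{-1/P}$ times this density. Then $q_0\leq K^P$. Restrict $\CE'$ to this class. By maximality, $b\bmod q_0r$ now has density at most $r^{1/P}$ with respect to the uniform law on the class, whenever $q_0r\leq Q^2$.

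Put $F_{q,t}(z,l)=F_q(B_t;z,y(t)+l)$, which lies in $[0,\lambda]$, and define $F^*_{q,t}$ by M\"obius inversion as before. Since $F_q$ is bounded and has frequencies $O(dY^2)$, it hardly varies as $c(\psi)$ moves within $\square$. So on $\CE'$
\[
\E_{t\in S}\sum_{q\leq Q}F^*_{q,t}(b(t))\geq(1+2^{-m/4})\lambda+\delta/2.
\]
Let $q_1\leq2/\delta$ be the step of $S$, and put $q_2=q_0q_1$. Group the terms according to $r=q/(q,q_2)$, and call the sum of a group $H_{r,t}$. If $r\leq Q/q_2$, then $H_{r,t}=\sum_{r'\mid r}\mu(r/r')F_{q_2r',t}$. Thus $H_{1,t}\leq\lambda$ and $|H_{r,t}|\leq r\lambda$. For larger $r$ we have $|H_{r,t}|\leq2(q_2r)^2$.

Let $b$ be uniform on the class. Averaging over its constant and linear coefficients shows that $H_{r,t}(b(t))$ and $H_{r,t'}(b(t'))$ are orthogonal unless $r$ divides $(t-t')/q_1$. That event has probability at most $(1.1/r)^m$. The function $H_{r,t}$ has period $q_2r$, and $(q_1r)^{1/P}\leq4r$. By the Cauchy--Schwarz inequality, the mean of $\E_tH_{r,t}(b(t))$ over $\CE'$ is therefore at most $2r^{1/2}(1.1/r)^{m/2}\max_t\|H_{r,t}\|_\infty$. For large $m$, the terms with $2\leq r\leq Q/q_2$ sum to at most $2^{-m/4}\lambda$, and the later terms to at most $\delta/4$. This is a contradiction.
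\end{proof}

\subsection{Two-stage sampling}

We need boxes of fixed dimension, for which the factor $1+2^{-m/4}$ is too crude to treat a difference of two functions. When the function subtracted is a nilsequence, we can pass through a box of large dimension. Fix $0<\eps<1/10$, and fix $m_1$ large enough for Lemma~\ref{mixing} with $2^{-m_1/4}\leq\eps$.

\begin{proposition}\label{twostage}
Let $n$ be fixed and $d\leq P$, and put $m=\lceil CP\rceil$ and $\sigma=e^{-CP}$. There are controlled $M$ and $\widehat M$, as large as we please, with the following property. Let $\widehat\psi\colon[\widehat M]^m\to\Z^n$ be the $(m,\widehat M,\sigma)$-sampler of a regular system on $B$. Let $\rho$ be an independent uniform $(m_1,M,\sigma)$-sampler on $[\widehat M]^m$, and put $\psi=\widehat\psi\circ\rho$.

Let $F\colon B\to[0,1]$, let $\chi\geq0$ be a nilsequence of complexity at most $P$, and let $S$ be a slice of $[M]^{m_1}$ of cost at most $P$. Suppose that with probability at least $e^{-P}$
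\[
\E_{t\in S}\bigl(F-(1+\eps)\chi\bigr)(\psi(t))\geq e^{-P}.
\]
Then $\E(F-\chi)\beta\gtrsim1$ for some cell weight $\beta$ of controlled modulus.
\end{proposition}

\begin{proof}
Put $\delta=e^{-P}$. We may ignore the rare event that a sampled box leaves its ambient box. With probability $\gg\delta$, the map $\widehat\psi$ is such that the inequality holds with conditional probability $\gg\delta$. Fix such a map and regard $F,\chi$ as functions on $[\widehat M]^m$. Partition this cube into slices $V$ by Lemma~\ref{slices}, applied to $\chi$ with a large power $P_1$ of $P$. We choose $M$ large in terms of the costs of these slices, and then $\widehat M$.

Take $t\in S$ at random. Let $V$ be the slice containing $\rho(t)$, let $q_V$ be its step, and put $\rho'(t')=\rho(t+q_Vt')$. In the coordinates of $V$ this map has the same steps as $\rho$. So, apart from boundary effects, it is a uniform $(m_1,M_V,\sigma^3)$-sampler on $V$, for a suitable length $M_V$ that is still large. Let $t'$ run over the points of $[M_V]^{m_1}$ divisible by the step of $S$. For fixed $t'$, the map $t\mapsto t+q_Vt'$ is injective on the set of those $t$ that stay in $S$ and in the same $V$. On average this set contains all but a proportion $\sigma$ of $S$. Hence averaging over $t$ and $t'$ reproduces the average over $S$. It follows that for some $V$, with probability $\gg\delta^2$, the mean of $F-(1+\eps)\chi$ along $\rho'$ is at least $\delta/2$.

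Put $v=\E_V\chi$. For the uniform sampler on $V$, the cell weights are normalised indicators of slices whose cost is at most $P_1$, if $P_1$ was chosen large. Lemma~\ref{mixing}(iii) shows that the mean of $\chi$ along $\rho'$ is almost always very close to $v$. So the mean of $F$ is at least $(1+\eps)v+\delta/3$ with probability $\gg\delta^2$. By Lemma~\ref{mixing}(ii), $F$ has mean at least $v+\delta/4$ on one of these slices $S'$. Thus $\E_{S'}(F-\chi)\geq\delta/5$.

By pigeonholing, a single slice $S'$ of cost $P^{O(1)}$ satisfies $\E_{S'}(F-\chi)\circ\widehat\psi\geq\delta/6$ with probability $\gtrsim1$. Apply Lemma~\ref{mixing}(ii) to $\widehat\psi$ and $(1+F-\chi)/2$, with $\lambda=1/2+\delta/20$. Since $2^{-m/4}\leq\delta/100$, its conclusion fails. So some cell weight has $\E(F-\chi)\beta\geq\delta/11$.
\end{proof}

\section{Lifting a density increment}\label{sec5}

The following is a coordinate-free version of the patches of~\cite{OA}. If $K\leq G$ is rational of codimension $d$, we identify $G/K$ with $\R^d$ using a rational complement adapted to the filtration. Then $G$ acts by polynomials of degree $O(1)$ with controlled coefficients.

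\begin{definition}[Patches and certificates]
A function $F\colon G/\Gamma\to[0,1]$ is a \emph{patch} with subgroup $K$ if
\[
F(y\Gamma)=\sum_{\gamma\in\Gamma/(\Gamma\cap K)}\Phi(y\gamma K)
\]
for some $\Phi\colon G/K\to[0,1]$. Its \emph{rank} is the codimension of $K$. It has complexity at most $P$ if $G/\Gamma$ does, $K$ is $e^P$-rational, and $\Phi$ is $e^P$-Lipschitz and supported in the ball of radius $e^P$.

A function $f\colon B\to[0,1]$ has an \emph{$(a,d,P)$-certificate} if $\E_B1_S(f-a)F(g\Gamma)\geq e^{-P}$ for some slice $S$, polynomial sequence $g$, and patch $F$ of rank at most $d$ and complexity at most $P$.
\end{definition}

Every Lipschitz function $G/\Gamma\to[0,1]$ is a patch with trivial subgroup. The point of the definition is that the rank may be far smaller than $\dim G$.

\begin{lemma}\label{patch}
Let $F$ be a patch with subgroup $K$, of rank at most $d$ and complexity at most $P$.
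\begin{enumerate}[(i)]
\item Let $\pi\colon G'\to G$ be a rational homomorphism, and let $\epsilon_0,\gamma_0\in G$ be bounded with $\gamma_0$ rational. Then $y\mapsto F(\epsilon_0\pi(y)\gamma_0\Gamma)$ is a sum of a controlled number of patches, with subgroups of the form $\pi^{-1}(\gamma K\gamma^{-1})$.
\item The average of $F$ over a rational normal subgroup $Z$ is a patch with subgroup $ZK$.
\end{enumerate}
All these patches have rank at most $d$ and complexity $P^{O(1)}$.
\end{lemma}

\begin{proof}
For (i), take a lattice $\Gamma'$ of controlled index with $\pi(\Gamma')\subseteq\gamma_0\Gamma\gamma_0^{-1}$, and split $\gamma_0\Gamma K/K$ into $\Gamma'$-orbits. The orbit of $\gamma K$ contributes a patch with subgroup $K'=\pi^{-1}(\gamma K\gamma^{-1})$ and kernel $yK'\mapsto\Phi(\epsilon_0\pi(y)\gamma K)$. Taking $y$ in a fundamental domain shows that each orbit that contributes has a bounded representative $\gamma$. The orbit map $G'/K'\to G/K$ is a closed polynomial embedding with a controlled polynomial left inverse, so the new kernel has bounded support. For (ii), unfold the integral and integrate $\Phi$ along the fibres of $G/K\to G/ZK$.
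\end{proof}

We keep $\eps$ and $m_1$ from Section~\ref{sec4}, and put $m_*=s+1+m_1$.

\begin{proposition}[Lifting]\label{lifting}
Let $B$ be a wide box of dimension at most $m_*$, and let $\phi\colon\Z^n\to\R^d$ be a polynomial with $d\leq P$. There are a box $U$ of dimension $m_*$ and width at least $e^P$, and a random affine map $\Psi\colon U\to\Z^n$, with the following properties.
\begin{enumerate}[(i)]
\item With probability at least $1-e^{-2P}$, the map $\Psi$ is injective, $\Psi(U)\subseteq B$, and each coordinate of $\phi\circ\Psi$ has height $O(1)$. The image of each point of $U$ is uniform on $B$ up to total variation $e^{-2P}$.
\item Let $f\colon B\to[0,1]$ and $0<a<1$. If $f\circ\Psi$ has an $(a,d',P)$-certificate with probability at least $e^{-P}$, then $f$ has an $(a/(1+\eps),\ d'+O(d),\ P^{O(1)})$-certificate.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Construction.} Put $M_0=\lceil\exp(P^C)\rceil$. Partition $B$ by Lemma~\ref{regular}, choose a slice $B_1$ with probability proportional to its size, and work in its coordinates. Write the maps of the $(s+1,M_0,e^{-CP})$-sampler on $B_1$ as $u\mapsto x+u\cdot\va$, and its weight as $w(x,\va)$. The vectors in $\va$ are the medium directions.

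Choose $\va$ uniformly. Express the coefficients $c_{I,I'}(x,\va)$, including those with $I'=0$, in bounded bases of the lattices $\CL_I$. This gives $O(d)$ polynomials in $x$. Regularise them by Lemma~\ref{regular}, choose a slice $B_2\subseteq B_1$ in the same way, and take the map $\psi=\widehat\psi\circ\rho$ of Proposition~\ref{twostage} on $B_2$. We use that proposition with a large power $P_2$ of $P$. None of the bounds in Steps 1 and 2 depends on $P_2$, so we may choose $P_2$ after them. Weight the whole choice by $w(\widehat\psi(0),\va)$, and put
\[
\Psi(u,t)=\psi(t)+u\cdot\va\qquad\text{on }U=[M_0]^{s+1}\times[M]^{m_1}.
\]

By Lemma~\ref{mixing}(i), with very high probability each $c_{I,I'}(\widehat\psi(\cdot),\va)$ is a constant plus an $\CL_I$-valued polynomial plus a very small error. So $w(\cdot,\va)$ is nearly constant along $\widehat\psi$. Hence for each $t$ the pair $(\psi(t),\va)$ has the law of the medium sampler, up to an error $\exp(-P_2)$. Another application of Lemma~\ref{mixing}(i) gives the assertions about heights and marginals. The ranges of the steps are far larger than the number of possible relations among them, so $\Psi$ is almost always injective. This proves (i).

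We turn to (ii). Fix $B_1$ for which the hypothesis holds with conditional probability $\gg e^{-P}$.

\smallskip
\textbf{Step 1: global nilsequences.} For $v$ on $B_1$ put
\[
\Delta_v(x,\va)=\sup_{T\in\CT_s(P)}\bigl|\E_{u}v(x+u\cdot\va)T(u)\bigr|,\qquad \|v\|=\E_{x,\va}w\Delta_v .
\]
Suppose that $|v|\leq1$ and $\|v\|\geq e^{-30P}$. By Theorem~\ref{inverse}, the $w$-average of $\|v(x+u\cdot\va)\|_{U^{s+1}}^{2^{s+1}}$ is at least $\exp(-P^{O(1)})$, with an exponent independent of $M_0$. The cubes in $[M_0]^{s+1}$ with linearly dependent edges contribute $O(1/M_0)$, which is much smaller. So there are a cube $(u_\omega)$ with independent edges, and a phase $\Theta$ of degree at most $s$ from the expansion of $w$, such that
\[
\Bigl|\E_{x,\va}e(\Theta(x,\va))\prod_\omega v(x+u_\omega\cdot\va)\Bigr|\gtrsim1 .
\]
Let $q\neq0$ be the determinant of the edges. Using the adjugate matrix, we can shift $(x,\va)$ so that the base vertex stays fixed and the $i$-th edge moves by $qy_i$, where $y_1,\dots,y_{s+1}$ range over small boxes. Only one vertex depends on all the $y_i$, and each monomial of $\Theta$ omits some $y_i$. The Cauchy--Schwarz inequality gives $\|v\|_{U^{s+1}}\gtrsim1$, so $v$ correlates with a nilsequence of degree $s$ and complexity $P^{O(1)}$.

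By Lemma~\ref{mixing}(i), the law of $x+u\cdot\va$ has density at most $2$ outside a set of negligible mass, which we may ignore. Lemma~\ref{HB} now gives a controlled combination $f_1=\sum c_i\chi_i$ of such nilsequences with $\|f-a-f_1\|\leq e^{-10P}$. Put $v=f-a-f_1$. With probability $\gg e^{-P}$ we have both a certificate for $f\circ\Psi$ and the bound
\begin{equation}\label{eq:strong}
\E_t\Delta_v(\psi(t),\va)\leq e^{-P}/8 .
\end{equation}
Since $w$ is controlled, we may fix $\va$ and $B_2$ so that both hold with probability $\gtrsim1$ for the map $\psi$ of Proposition~\ref{twostage}. Call such $\psi$ \emph{good}.

\smallskip
\textbf{Step 2: the local increment is global.} Let $\psi$ be good, with certificate
\[
\E_{u,t}1_{S_1}(u)1_{S_2}(t)\,(f-a)(\psi(t)+u\cdot\va)\,F(h(u,t)\Gamma_H)\geq e^{-P}.
\]
Let $\mathbf H$ be the group of polynomial sequences $\Z^{s+1}\to H$. Filter it by the subgroups of sequences with values in $H_j$, and take the $\Gamma_H$-valued sequences as its lattice. This is a nilmanifold of complexity $P^{O(1)}$, and $t\mapsto h(\cdot,t)$ is a polynomial sequence in it. For each $u$, let $F_u$ be the pullback of $F$ under evaluation at $u$.

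Apply Lemma~\ref{goursat} on $[M]^{m_1}$ to this sequence, with $H^\circ=\mathbf H$ and with the family of all nilsequences $t\mapsto\chi_i(\psi(t)+u\cdot\va)$. By~\eqref{eq:goursat}, replacing $F_u$ by $\overline{F_u}$ hardly changes the correlation with $f_1$. For fixed $t$, the function $u\mapsto1_{S_1}(u)\overline{F_u}(t)$ is an average of members of $\CT_s(P)$. So~\eqref{eq:strong} bounds the correlation with $v$ both before and after the replacement. Hence for some $u$, with $f_u(x)=f(x+u\cdot\va)$,
\[
\E_t1_{S_2}(t)(f_u-a)(\psi(t))\overline{F_u}(t)\geq e^{-P}/2.
\]

The orbit supplied by Lemma~\ref{goursat} is $g\circ\psi$, where $g$ is a product of translates of the orbits of the $\chi_i$. On each frozen slice $g(\psi(t))\Gamma$ is close to some $y_0J\Gamma$. By Lemma~\ref{patch}, the function $F_u^*$ on this subnilmanifold is a sum of patches with subgroups $K\leq J$ such that $\dim J-\dim K\leq d'$.

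For $r>0$, define the $r$-\emph{tube} to be the set of $y\Gamma$ such that $y\gamma J$ is within $r$ of $y_0J$ in $G/J$ for some $\gamma\in\Gamma$. There is $r_0\gtrsim1$ such that the coset $\gamma J$ is unique in the $r_0$-tube. Let $r$ be a small constant multiple of $r_0$. Let $\tau\colon G/\Gamma\to[0,1]$ be a Lipschitz function equal to $1$ on the $r$-tube and to $0$ outside the $2r$-tube. Freeze finely, and use a fine partition of unity on $G/K$. We find a slice $S$ and a patch $T\leq1/2$ on $G/\Gamma$, with subgroup $K$ and supported in the $r$-tube, such that
\[
\E_{t\in S}\bigl((f_u-a)T\bigr)(\psi(t))\gtrsim1,\qquad \tau(\psi(t))=1\quad\text{for }t\in S.
\]
Here and below we write $T(x)$ and $\tau(x)$ for the values at $g(x)\Gamma$. All of $u,g,\Gamma,J,K,T,\tau,S$ can be drawn from a list of controlled length that does not depend on $\psi$. So we may assume that they are the same for all good $\psi$.

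\smallskip
\textbf{Step 3: return to a level set.} Put $a'=a/(1+\eps)$. Apply Proposition~\ref{twostage} to the function $f_uT$ and the nilsequence $a'T+1-\tau$. We obtain a cell weight $\beta$ on $B_2$ with
\begin{equation}\label{eq:cell}
\E\bigl((f_u-a')T-(1-\tau)\bigr)\beta\gtrsim1.
\end{equation}
On the slice that supports it, $\beta$ is a controlled multiple of a patch on a torus $W/q\CL$ with $\dim W=O(d)$.

\smallskip
\textbf{Step 4: the rank.} The subgroup $K$ has small codimension in $J$, but not in $G$. We use the term $1-\tau$ to correct this. On the slice of $\beta$, apply Lemma~\ref{goursat} to the sequence $(\theta,g)$ in $W\times G$, with $H^\circ=G$ and $\CD=\{1\}$. We get a subgroup $G^*\leq W\times G$, and $H^*=G^*\cap G$ has codimension at most $\dim W$ in $G^*$. As $\beta$ is invariant under $H^*$, we may replace $\tau$ by $\overline\tau$ in~\eqref{eq:cell}. Freeze, and pass to a slice on which the inequality persists.

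By Lemma~\ref{patch}(i), $\beta T$ is now a controlled multiple of a sum of patches on $G^*$, with subgroups $H^*\cap\gamma K\gamma^{-1}$. Call such a patch \emph{parallel} if $H^*\subseteq\gamma J\gamma^{-1}$. A parallel patch has rank at most $\dim W+d'$.

We claim that $\overline\tau\leq1/2$ on the support of any other patch. At a point of this support, consider the flow along a generic one-parameter subgroup of $H^*$. It equidistributes in the $H^*$-leaf through the point. Each coset in $\Gamma J/J$ traces a polynomial curve of degree $O(1)$ in $G/J$. The curve that starts in the $r_0$-ball about $y_0J$ is not constant, because the patch is not parallel. No other curve starts in that ball, so every curve that meets the ball is nonconstant. By Remez's inequality, such a curve spends a proportion at most $O((r/r_0)^c)$ of each visit to the $r_0$-ball inside the $2r$-ball. Visits by different curves are disjoint in time. This proves the claim.

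Since $(f_u-a')T\leq1/2$, the contribution of the patches that are not parallel is at most that of $1-\overline\tau$. So the parallel patches contribute $\gtrsim1$, and so does one of them. Translate by $u\cdot\va$, and discard any points that leave $B_1$, which can only increase the sum. This is the required certificate.
\end{proof}

\section{The iteration and the density bound}\label{sec6}

\subsection{Progressions of differences}

Fix $L$ and $\ell$. Call $f\colon B\to[0,1]$ \emph{poor} if there is no nonzero vector $y$ such that $y,2y,\dots,\ell y$ are all differences of $k$-APs in the support of $f$. If $f$ is poor and $\Psi$ is an injective affine map from a box into $B$, then $f\circ\Psi$ is poor.

Say that the \emph{rule} $(\gamma,d,P)$ holds if the following is true for all $a\geq e^{-L}$. Every poor function of mean at least $a$, on a box of dimension at most $m_*$ and width at least $e^P$, has a $(\gamma a,d,P)$-certificate. We take $\eps$ small in terms of $k$ and the constant $\eta_0$ of Proposition~\ref{counting}. This fixes $m_*$.

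\begin{lemma}\label{base}
The rule $(1+\eta_0,P_0,P_0)$ holds for some $P_0=(L+\log\ell)^{O(1)}$.
\end{lemma}

\begin{proof}
Put $P=C(L+\log\ell)$, and suppose that $f$ has no such certificate. Pass to a sub-box of cost $O(L)$, with prime sides, on which $f$ has mean at least $(1-\eta_0)a$. There $f'=f/((1+\eta_0)a)$ satisfies $f'\preceq_{s,P^C}1$. Set $f'$ to zero within relative distance $\eta_0/m_*$ of the boundary. This preserves the comparison, and the comparison shows that $\E f'\geq1-5\eta_0$ afterwards. Proposition~\ref{counting} therefore applies.

Choose $y$ at random with $1\leq y_i\leq\eta_0N_i/(km_*\ell)$. The probability that one of $y,\dots,\ell y$ is exceptional is $O(\ell^{m_*+1}e^{-P})<1$. A progression in the support of $f'$ with one of these differences does not wrap around. So $f$ is not poor.
\end{proof}

A certificate has \emph{depth} at most $r$ if its subgroup satisfies $KG_{s+1-r}=G$. Every certificate has depth at most $s$. At depth $0$ the patch is constant, so $f$ has mean at least $a$ on a slice of cost at most $P$.

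\begin{lemma}[Descent]\label{descent}
Let $F(g\Gamma)$ be a patch of rank at most $d$, complexity at most $P$ and depth at most $r$, where $1\leq r\leq s$. There is a polynomial $\phi$ with at most $d$ coordinates that has the following property. Suppose that $\Psi$ is an affine map on a wide box $U$, that $\phi\circ\Psi$ has height $O(1)$, and that $\E_U((f-a)F(g\Gamma))\circ\Psi\geq e^{-P}$. Then $f\circ\Psi$ has an $(a,d,P^{O(1)})$-certificate of depth at most $r-1$.
\end{lemma}

\begin{proof}
Put $G^-=KG_{s+2-r}$. It contains $[G,G]$, so it is normal, and $G/G^-$ is a vector space of dimension at most $d$. Let $\phi$ be the image of $g$ there, in a basis of the image of $\Gamma$. Then $g\circ\Psi$ factors through $G^-$. Freeze, apply Lemma~\ref{patch}(i), and choose a slice and a patch by averaging. The new subgroup $K'$ is a conjugate of $K$, so $K'G_{s+2-r}=G^-$.
\end{proof}

\begin{lemma}[Doubling]\label{doubling}
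Let $\gamma\geq1$ and $1\leq d\leq P$. The rule $(\gamma,d,P)$ implies the rule $((1+\eps)^{-s}\gamma^2,\ Cd,\ P^C)$.
\end{lemma}

\begin{proof}
We prove the following by induction on $r$. Let $Q\geq P$ and $a\geq e^{-L}$. Let $f$ be poor, on a box of dimension at most $m_*$ and width at least $\exp(Q^{C_r})$. If $f$ has an $(a,d,Q)$-certificate of depth at most $r$, then it has a $((1+\eps)^{-r}\gamma a,\ C_rd,\ Q^{C_r})$-certificate.

For $r=0$, apply the rule on the slice. For $r\geq1$, pass to the slice of the certificate, and take $\phi$ from Lemma~\ref{descent}. Let $\Psi$ be given by Proposition~\ref{lifting}, with a large power of $Q$ as its parameter. By part (i) of that proposition, the hypotheses of Lemma~\ref{descent} hold with parameter $O(Q)$ and with probability $\gg e^{-Q}$. When they do, $f\circ\Psi$ is poor and has a certificate of depth at most $r-1$, so the induction hypothesis applies to it. Part (ii) completes the step.

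Now apply the rule once, and then the case $r=s$ with $\gamma a$ in place of $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
Apply Lemma~\ref{doubling} $i$ times to the rule of Lemma~\ref{base}. As $\eps$ is small in terms of $\eta_0$, we obtain a rule $(\gamma,d,P)$ with
\[
\log\gamma\gg2^i,\qquad d=C^iP_0,\qquad P=P_0^{C^i}.
\]
Take the largest $i$ with $C^i\leq\sqrt L$. Then $\log\gamma\gg L^c$ for some $0<c<1/2$, while $d=P_0^{O(1)}$ and $\log P\leq\sqrt L\log P_0$.

Suppose that $1_A$ is poor and has mean at least $a\geq e^{-L}$ on a progression of length $N'\geq\exp(P^C)$. The rule gives a $(\gamma a,d,P)$-certificate. We recall Schmidt's recurrence theorem in the form given in~\cite[Section 2]{LSS2}. Given $d$ polynomials, an interval of length $T$ splits into progressions of average length at least $T^{\kappa}/2$, on each of which the polynomials vary by $O(T^{-\kappa})$ modulo $1$, where $\kappa=(d+1)^{-O(1)}$. On these progressions they have height $O(1)$. Discard the very short ones, choose one of the others by averaging, and apply Lemma~\ref{descent}. After $s$ such steps we have a progression of length $N''$, with $\log N''\geq d^{-O(1)}\log N'$, on which $1_A$ has mean at least $\gamma a$.

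This can happen at most $O(L^{1-c})$ times. Hence
\[
\log\log N\ll L^{1-c}\log d+\log P\ll L^{1-c}\log(L+\log\ell),
\]
contrary to the hypothesis.
\end{proof}

\subsection{Shifted primes}

Let $N$ be large and $z=\exp((\log N)^{1/10})$. Let $\mathcal Z$ be the set of $d\geq1$ for which $d+1$ has no prime factor below $z$.

\begin{lemma}\label{rough}
If $A\subseteq[N]$ has no $k$-AP with shifted prime difference, then it has $\ll N^2\exp(-(\log N)^{c_1})$ $k$-APs with difference in $\mathcal Z$, for some $c_1=c_1(k)>0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the von Mangoldt function. Let $\Lambda_{\mathrm C}$ be $\prod_{p<z}(1-1/p)^{-1}$ times the indicator of the integers with no prime factor below $z$. If there is a Siegel zero $\beta$ at level $z$, with character $\chi$ of conductor $q$, put $\Lambda_{\mathrm S}(n)=\Lambda_{\mathrm C}(n)(1-n^{\beta-1}\chi(n))$. Otherwise put $\Lambda_{\mathrm S}=\Lambda_{\mathrm C}$. We have
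\[
\|\Lambda-\Lambda_{\mathrm S}\|_{U^k[N]}\ll\delta\coloneqq\exp(-(\log N)^c),\qquad \|\Lambda_{\mathrm S}-\Lambda_{\mathrm C}\|_{U^k[N]}\ll q^{-c}.
\]
The first bound is due to Leng~\cite{Leng} (see also~\cite[Section 3]{KMTT}), and the second to Tao and Ter\"av\"ainen~\cite[Section 2]{TT}.

The number of $k$-APs in $A$, weighted by $\Lambda(d+1)$, is $O(N^{3/2})$, since only higher prime powers contribute. By the generalised von Neumann inequality, changing the weight changes this count by $O(N^2)$ times the $U^k[N]$ norm of the change. If there is no Siegel zero, or if $q\geq\delta^{-1/2}$, compare with $\Lambda_{\mathrm C}$. Otherwise compare with $\Lambda_{\mathrm S}$, and note that $\Lambda_{\mathrm S}(d+1)\gg1-\beta\gg1/q\geq\delta^{1/2}$ for $d\in\mathcal Z$.
\end{proof}

\begin{lemma}\label{sieve}
Let $\ell=\lceil(\log N)^5\rceil$. For all but $N\exp(-(\log N)^{1/5})$ integers $d\leq N$, one of $d,2d,\dots,\ell d$ lies in $\mathcal Z$.
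\end{lemma}

\begin{proof}
Put $y=(\log N)^{1/2}$, and fix $d$ modulo $\prod_{p\leq y}p$. By the lower bound sieve~\cite{HR}, there are $\gg\ell/\log y$ values $t\leq\ell$ for which $td+1$ has no prime factor up to $y$. Choose $r=\lfloor(\log N)^{2/5}\rfloor$ of them in an interval of length $y$. A prime $p>y$ then divides at most one of these $r$ numbers $td+1$.

Suppose first that the residues of $d$ modulo the primes $y<p<z$ are independent and uniform. Each $td+1$ avoids all these primes with probability $\gg1/\log z$. The events that $td+1$ is hit are negatively associated, as for balls thrown independently into bins~\cite{DR}. So all $r$ are hit with probability at most $\exp(-cr/\log z)\leq\exp(-(\log N)^{1/4})$.

For $d\leq N$, expand the same probability by inclusion--exclusion into $2^r$ sifting densities. Estimate each by Brun's pure sieve, truncated at $j=2\lceil y\rceil$ prime factors. Each differs from its value in the independent model by
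\[
\ll(Cr\log\log z/j)^j+(rz)^{j+1}e^{2y}/N\ll e^{-y}.
\]
The total error $2^re^{-y}$ is acceptable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $N$ is large and that $A$ has density at least $\alpha=\exp(-(\log\log N)^{1+c_k})$. Put $N'=\lfloor\exp((\log N)^{c_2})\rfloor$, where $0<c_2<\min(c_1,1/5)$. Choose $x_0\leq N$ and $d_0\leq N/N'^2$ uniformly at random, and let
\[
A'=\{n\in[N']:x_0+nd_0\in A\}.
\]
With probability at least $\alpha/3$, this set has density at least $\alpha/2$. By Lemma~\ref{rough}, the probability that $dd_0\in\mathcal Z$ for some $d\in D_k(A')$ is $\ll N'^4\exp(-(\log N)^{c_1})$. The probability that $dd_0$ is exceptional in Lemma~\ref{sieve} for some $d\leq N'$ is $\ll N'^3\exp(-(\log N)^{1/5})$. Both are $o(\alpha)$, so we can choose $x_0,d_0$ for which $A'$ is dense and neither event occurs.

Apply Theorem~\ref{structure} to $A'$, with $L=\log(2/\alpha)$ and with $\ell$ as in Lemma~\ref{sieve}. Its hypothesis holds if $c_k$ is small, since $\log\log N'\gg\log\log N$. We obtain $d\leq N'$ with $td\in D_k(A')$ for all $t\leq\ell$. As $dd_0$ is not exceptional, $tdd_0\in\mathcal Z$ for one such $t$. This is a contradiction.
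\end{proof}

\end{document}
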